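\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}

\title{Kazhdan Groups with Linear Homology Growth via\\ Sparse Linear Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
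We study the finite-index subgroups of groups with Kazhdan's property (T). Such subgroups have no first homology over the reals. It has been expected that their first homology modulo a prime, and even their number of generators, grows sublinearly in the index.

We show that both can grow linearly, at almost the rate of a free group. For every prime $p$ and every $\eps>0$, there is a finitely presented Kazhdan group $\Gamma$ of rank $r$ with an infinite chain of normal subgroups $\Gamma_i$ such that $\dim H_1(\Gamma_i;\F_p)\ge(1-\eps)\,r\,[\Gamma:\Gamma_i]$. This refutes the rank gradient conjecture for Kazhdan groups in its form for arbitrary chains. It also gives hyperbolic Kazhdan groups with at least exponential subgroup growth. The proof encodes a sparse system of linear equations in a 2-complex and derives property (T) from the minimum distance of the system. Our chains have nontrivial intersection, and we do not settle the conjecture for Farber chains.
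\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Property (T), Homology Growth, and Rank Gradient}

For a finitely generated group $\Gamma$, let $\rk(\Gamma)$ be its least number of generators and let $d_p(\Gamma)=\dim H_1(\Gamma;\F_p)$. Every subgroup $H$ of finite index satisfies Schreier's inequality
\begin{equation}\label{eq:schreier}
d_p(H)\le \rk(H)\le 1+(\rk(\Gamma)-1)[\Gamma:H],
\end{equation}
with equality for free groups. A \emph{chain} is a strictly decreasing infinite sequence $(\Gamma_i)$ of finite-index subgroups. Its \emph{rank gradient}, introduced by Lackenby~\cite{Lac05}, is $\lim_i(\rk(\Gamma_i)-1)/[\Gamma:\Gamma_i]$. The chain has \emph{linear growth of mod $p$ homology} if $d_p(\Gamma_i)\ge c[\Gamma:\Gamma_i]$ for some $c>0$.

Groups with property (T), or \emph{Kazhdan groups}, are in many ways the opposite of free groups. Their finite-index subgroups have finite abelianization, and their finite quotients form expanders. Three related questions ask how far this contrast goes.

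\begin{enumerate}
\item \emph{Can a Kazhdan group have positive rank gradient?} Ab\'ert and Nikolov~\cite{AN12} conjectured that it cannot. One can ask this for all chains, or only for Farber chains, such as normal chains with trivial intersection.
\item \emph{Can a finitely presented group have linear growth of mod $p$ homology without being large?} A group is \emph{large} if a finite-index subgroup maps onto a non-abelian free group. Lackenby~\cite{Lac09} proved that linear growth along a subnormal chain with $p$-power indices forces either largeness or property $(\tau)$ for the chain. We know of no earlier example that is not large.
\item \emph{Can a Kazhdan group have exponentially many subgroups of index at most $n$?} The strongest earlier bound we know is $2^{n^\beta}$, for some $\beta>0$ and infinitely many $n$. It follows from work of Ershov and Jaikin-Zapirain on Golod--Shafarevich groups~\cite{Ers11}.
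\end{enumerate}
We answer the first question for arbitrary chains, and we answer the second and third. All three answers are yes.

\subsection{Encoding Linear Equations in 2-Complexes}

Ding, Kyng, Probst Gutenberg, and Zhang~\cite{DKPZ22} showed that the boundary operator of a 2-complex can simulate any sparse system of linear equations. Their gadget joins punctured spheres to loops by tubes, with one tube for each occurrence of a variable in an equation. They use it to prove that solving linear equations in combinatorial Laplacians is as hard as solving general linear equations.

We use a presentation complex, which encodes equations in a similar way, to prescribe the homology of infinitely many finite covers at once. Our input is a system over $\F_p$ that is invariant under a Kazhdan group $G$. If the system has more variables than equations, then the covers have linear homology. The difficulty is to make the fundamental group of the complex Kazhdan. We show that the following condition is enough.

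\begin{definition*}[Informal: robust system]
A $G$-invariant system is \emph{robust} if a $G$-invariant random solution cannot be both nonzero and very sparse.
\end{definition*}

\subsection{Our Contributions}

\begin{theorem}[Informal First Main Theorem]
Some Kazhdan groups have a normal chain along which mod $p$ homology grows linearly. The rate can be within a factor $1-\eps$ of the upper bound \eqref{eq:schreier}.
\end{theorem}

The group can be taken finitely presented, or instead residually finite. If we give up the sharp constant, it can be taken torsion-free and hyperbolic. The formal statements are Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}. In the language of~\cite{DKPZ22}, we obtain bounded-degree 2-complexes whose real 1-Laplacians are invertible with bounded condition number, although their first Betti numbers modulo $p$ are linear in their size (Theorem~\ref{thm:complex}).

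One might suspect that the linear growth is an effect of a badly chosen chain. For rank, it need not be.

\begin{theorem}[Informal Second Main Theorem]
Some Kazhdan groups have infinitely many finite-index subgroups, and every one of these subgroups needs almost as many generators as \eqref{eq:schreier} allows.
\end{theorem}

The formal statement is Theorem~\ref{thm:absolute}.

\paragraph{What We Do Not Prove.}
The chains in the first theorem have nontrivial intersection, and the groups in the second are not residually finite. Thus we do not decide whether a Kazhdan group can have positive rank gradient along a Farber chain. By~\cite{AN12,HP20}, such a group would fail to have fixed price.

\subsection{Related Works}

\paragraph{Rank Gradient and Cost.}
Hutchcroft and Pete~\cite{HP20} proved that infinite Kazhdan groups have cost one. Fr\k{a}czyk, Mellick, and Wilkens~\cite{FMW23} proved fixed price one for lattices in higher-rank simple Lie groups, together with sublinear growth of rank. In the other direction, the lamplighter group has a normal chain with positive rank gradient~\cite{AJN11}. Our groups are obtained from wreath products $\F_p^d\wr G$ and have linear homology for the same reason as the lamplighter group. The wreath products themselves are never Kazhdan for infinite $G$~\cite{CMV04}. In Section~\ref{sec:absolute} we add infinitely many relations of summable cost, an idea we take from Osin~\cite{Osi11} and Schlage-Puchta~\cite{Sch12}.

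\paragraph{Codes and Expanding Groups.}
Our equations define a Tanner code~\cite{Tan81}, and our distance argument is a measure-theoretic version of that of Sipser and Spielman~\cite{SS96}. The closest earlier use of codes is by Alon, Lubotzky, and Wigderson~\cite{ALW01} and by Meshulam and Wigderson~\cite{MW04}. They deduce the expansion of finite semidirect products from the distance of an invariant code. Their codes are chosen separately for each finite group. We use one finite list of local equations for a single infinite group, and this is what yields property (T). Lackenby~\cite{Lac09} studied the reverse direction, from linear homology growth to good codes.

\paragraph{Semidirect Products.}
Proving property (T) for an extension by an abelian group through spectral measures is a classical method; see~\cite{BHV08,CT11}. Lemma~\ref{lem:kazhdan} is a quantitative instance of it.

\subsection{Organization of the Paper}
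Section~\ref{sec:prelim} collects definitions and the published results that we use. Section~\ref{sec:results} states the theorems and outlines the proof. Section~\ref{sec:reduction} turns a robust system into a 2-complex with Kazhdan fundamental group, and Section~\ref{sec:system} constructs robust systems with few equations. Section~\ref{sec:growth} combines the two steps. Section~\ref{sec:absolute} treats all finite-index subgroups.

\section{Preliminaries}\label{sec:prelim}

\subsection{Property (T)}

Let $\Gamma$ be generated by a finite set $T$. For a unitary representation $\pi$ of $\Gamma$, let $P$ be the orthogonal projection onto the invariant vectors. A number $\kappa\in(0,1]$ is a \emph{Kazhdan constant} for $T$ if
\begin{equation}\label{eq:kazhdan}
\kappa\norm{\xi-P\xi}\le\max_{t\in T}\norm{\pi(t)\xi-\xi}
\end{equation}
for all $\pi$ and all vectors $\xi$. The group is \emph{Kazhdan} if such a constant exists. To prove \eqref{eq:kazhdan}, it suffices to show that a representation has a nonzero invariant vector whenever some unit vector is moved at most $\kappa$ by each $t\in T$. Indeed, one can apply this statement to the orthogonal complement of the invariant vectors.

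\begin{fact}[See \cite{BHV08}]\label{fact:basic}
Property (T) passes to quotients and to finite-index subgroups. A Kazhdan group $\Gamma$ has finite abelianization, and $H^1(\Gamma,\pi)=0$ for every unitary representation $\pi$. The groups $\SL_3(\Z)$ and $\SL_3(\F_\ell[t])$, for $\ell$ prime, are finitely generated and Kazhdan.
\end{fact}

\begin{fact}[Shalom \cite{Sha00}]\label{fact:shalom}
Let $F$ be a finitely generated free group, and suppose that $F/K$ is Kazhdan. Then $K$ has a finite subset whose normal closure $K_0$ makes $F/K_0$ Kazhdan.
\end{fact}

\begin{fact}[Cornulier \cite{Cor05}]\label{fact:cornulier}
Every Kazhdan group is a quotient of a torsion-free hyperbolic Kazhdan group.
\end{fact}

\subsection{Invariant Systems of Linear Equations}

Fix a prime $p$ and a finitely generated group $G$. Write $[d]=\{1,\dots,d\}$. An \emph{equation} in $d$ variables is a finite list $E$ of pairs $(g,j)\in G\times[d]$. Coefficients are encoded by repeating pairs. A \emph{system} is a tuple $\calA=(E_1,\dots,E_m)$ of equations, and its solution space is
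\[
\Sol=\Big\{x\in\F_p^{G\times[d]}:\ \sum_{(g,j)\in E_a}x(hg,j)=0\ \text{ for all }h\in G,\ a\in[m]\Big\}.
\]
This is a compact abelian group, and $G$ acts on it by $(\gamma x)(h,j)=x(\gamma^{-1}h,j)$.

The \emph{module} $V$ of the system is the left $\F_p[G]$-module with generators $e_1,\dots,e_d$ and relations $\sum_{(g,j)\in E_a}ge_j=0$ for $a\in[m]$. We identify $\Sol$ with $\Hom(V,\F_p)$ through $x(he_j)=x(h,j)$. Then $\Sol$ is the Pontryagin dual of $V$, with $x$ corresponding to the character $v\mapsto\exp(2\pi i\,x(v)/p)$.

For a $G$-module $W$ and a subgroup $N\le G$, let $W_N$ be the quotient of $W$ by the span of $\{nw-w:n\in N,\ w\in W\}$. The space $\Sol^N$ of $N$-invariant solutions is the dual of $V_N$. If $N$ has finite index, then $\Sol^N$ is defined by $m[G:N]$ equations in $d[G:N]$ unknowns. Hence
\begin{equation}\label{eq:count}
\dim V_N=\dim\Sol^N\ge(d-m)[G:N].
\end{equation}

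\begin{definition}[Robust system]\label{def:robust}
Let $\rho\ge1$. The system is \emph{$\rho$-robust} if every finite $G$-invariant Borel measure $\mu$ on $\Sol$ satisfies
\[
\mu\{x\ne0\}\le\rho\sum_{j=1}^d\mu\{x(1,j)\ne0\}.
\]
It is \emph{robust} if it is $\rho$-robust for some $\rho$.
\end{definition}

\section{Main Results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $p$ be a prime and $\eps\in(0,1)$. There is a Kazhdan group $\Gamma$ with normal subgroups $\Gamma=\Gamma_0>\Gamma_1>\cdots$ such that $[\Gamma:\Gamma_i]=p^i$ and
\[
\rk(\Gamma_i)\ge d_p(\Gamma_i)\ge(1-\eps)\rk(\Gamma)\,[\Gamma:\Gamma_i]\qquad\text{for all }i\ge0.
\]
We can require $\Gamma$ to be finitely presented. Alternatively, we can require it to be residually a finite $p$-group.
\end{theorem}

A Kazhdan group is not large, by Fact~\ref{fact:basic}. So the finitely presented case shows that the second alternative in Lackenby's dichotomy can hold without the first.

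\begin{corollary}\label{cor:growth}
For every prime $p$, there are a torsion-free hyperbolic Kazhdan group $\Lambda$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item $\Lambda$ has a chain of normal subgroups $\Lambda_i$ of index $p^i$ with $d_p(\Lambda_i)\ge cp^i$. In particular, the finite group $H_1(\Lambda_i;\Z)$ has order at least $p^{cp^i}$.
\item For all large $n$, $\Lambda$ has at least $2^{cn}$ subgroups of index at most $n$.
\item For all large $n$, $\Lambda$ has at least $2^{cn}$ inequivalent irreducible unitary representations of dimension at most $n$.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:complex}
For every prime $p$, there are constants $c,C>0$ and connected simplicial 2-complexes $X_i$ with $n_i\to\infty$ vertices and vertex degrees at most $C$ such that:
\begin{enumerate}
\item all eigenvalues of the real Laplacian $\calL_1=\partial_1^\top\partial_1+\partial_2\partial_2^\top$ of $X_i$ lie in $[c,C]$;
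\item $\dim H^1(X_i;\F_p)\ge cn_i$;
\item every $\F_p$-valued 1-cocycle that is not a coboundary is nonzero on at least $cn_i$ edges.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:absolute}
For every $\eps\in(0,1)$, there is a Kazhdan group $\Gamma$ with infinitely many finite-index subgroups such that every finite-index subgroup $H$ satisfies
\[
\rk(H)\ge(1-\eps)\rk(\Gamma)\,[\Gamma:H].
\]
\end{theorem}

\subsection{Overview of Our Proof}

\paragraph{Encoding the System.}
We start with a presentation complex of a Kazhdan group $G$ and add a loop for each variable. Each equation becomes a punctured sphere, joined by tubes to the loops of its variables. We read the complex through its cocycles, so spheres and loops exchange the roles they have in~\cite{DKPZ22}. On the cover associated with $N\le G$, the new cohomology is exactly $\Sol^N$.

\paragraph{Removing the Real Homology.}
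Over the reals, too, these equations would have linearly many solutions, which would contradict property (T). We therefore add discs that make the loops commute and have order $p$. These discs impose no condition on $\F_p$-valued cocycles. With all of them attached, the fundamental group is $V\rtimes G$.

\paragraph{Obtaining Property (T).}
An almost invariant vector for $V\rtimes G$ is close to a $G$-invariant vector. The spectral measure of the latter is an invariant random solution whose coordinates are rarely nonzero. Robustness forces this solution to be identically zero with positive probability, and that gives an invariant vector.

\paragraph{Discussion.}
\begin{itemize}
\item \emph{Why do the tubes follow paths in the base complex?}\\
With free tubes, the complex maps onto the incidence graph of the system, and its fundamental group has a free quotient. Gluing one seam of each tube to the base removes these extra loops.
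\item \emph{Why must the base group be Kazhdan?}\\
It is a quotient of the group we build, so this is necessary. We also need it for the code. Invariant measures on $\Sol$ can come from any measure-preserving action of $G$, and property (T) provides one mixing bound for all of them.
\end{itemize}

\section{Reducing Invariant Linear Equations to 2-Complexes}\label{sec:reduction}

\subsection{Reduction Algorithm}

\noindent\textbf{Algorithm \textsc{BuildComplex}}\\
\textbf{Input}: a finite presentation $G=\langle T\mid R\rangle$, a system $\calA$ in $d$ variables, and $L\in\{1,2,\dots,\infty\}$.\\
\textbf{Output}: a 2-complex $X(L)$, which is finite if $L<\infty$.
\begin{enumerate}
\item Let $B$ be the presentation complex of $G$. It has one vertex.
\item For each $j\in[d]$, attach a loop $y_j$ at this vertex.
\item For each nonempty equation $((g_1,j_1),\dots,(g_k,j_k))$, choose words $w_1,\dots,w_k$ representing $g_1,\dots,g_k$. Take a sphere with $k$ holes and join the $i$th hole to $y_{j_i}$ by a tube. Draw $k$ seams from a common point of the sphere, with the $i$th seam running down the $i$th tube, and glue this seam to the path $w_i$ in $B$. The surface cut along its seams is a disc. So this step attaches one 2-cell along the word
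\[
(w_1y_{j_1}w_1^{-1})(w_2y_{j_2}w_2^{-1})\cdots(w_ky_{j_k}w_k^{-1}).
\]
\item For each $j\in[d]$, attach a 2-cell along $y_j^p$.
\item For all $i,j\in[d]$ and each word $w$ in $T^{\pm1}$ of length at most $L$, attach a 2-cell along the commutator $[y_i,wy_jw^{-1}]$.
\end{enumerate}

For $L=\infty$, Steps 1, 2, 4, and 5 give the standard presentation of the wreath product $\F_p[G]^d\rtimes G$. Step 3 then divides the abelian part by the submodule generated by the equations. Thus
\begin{equation}\label{eq:pi1}
\pi_1X(\infty)=V\rtimes G,\qquad y_j\mapsto e_j.
\end{equation}
For every $L$, we have surjections $\pi_1X(L)\to V\rtimes G\to G$, and $\pi_1X(L)$ is generated by $|T|+d$ elements.

\subsection{Relation Between Solutions and Cocycles}

For a finite-index subgroup $N\le G$, let $X(L)_N$ be the cover of $X(L)$ corresponding to the preimage of $N$.

\begin{lemma}\label{lem:exact}
For every $L$, we have $H^1(X(L)_N;\F_p)\cong H^1(N;\F_p)\oplus\Sol^N$.
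\end{lemma}

\begin{proof}
The cover has one vertex for each coset $Nh$. Its 1-skeleton consists of the 1-skeleton of the corresponding cover $B_N$ of $B$, together with $d$ loops at each vertex. So a 1-cochain is a pair $(\alpha,x)$, where $\alpha$ is a cochain on $B_N$ and $x(Nh,j)$ is the value on the $j$th loop at $Nh$.

The cells of $B_N$ require $\alpha$ to be a cocycle. Consider the lift of the cell of an equation $E$ that starts at $Nh$. Its boundary traverses each seam once in each direction, so the values of $\alpha$ cancel. The remaining condition is $\sum_{(g,j)\in E}x(Nhg,j)=0$.

The boundary of a cell from Step 4 covers one loop $p$ times. The boundary of a cell from Step 5 traverses each edge equally often in both directions. Neither imposes a condition. Finally, coboundaries vanish on loops, so they are exactly the pairs $(\alpha,0)$ with $\alpha$ a coboundary of $B_N$.
\end{proof}

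\subsection{Bounding the Kazhdan Constant of the New Group}

The next lemma does not need $G$ to be finitely presented.

\begin{lemma}\label{lem:kazhdan}
Suppose that $G$ has Kazhdan constant $\kappa$ for a finite generating set $T$, and that $\calA$ is $\rho$-robust. Then $V\rtimes G$ has Kazhdan constant
\[
\theta=\frac{\kappa}{2p\sqrt{\rho d}}
\]
for the generating set $T\cup\{e_1,\dots,e_d\}$.
\end{lemma}

\begin{proof}
Let $\pi$ be a unitary representation of $V\rtimes G$, and let $\xi$ be a unit vector that each generator moves by at most $\theta$. We will find a nonzero invariant vector.

Let $\zeta$ be the projection of $\xi$ onto the $G$-invariant vectors. By \eqref{eq:kazhdan}, $\norm{\xi-\zeta}\le\theta/\kappa$. Therefore
\[
\norm{\zeta}^2\ge1-\frac{\theta^2}{\kappa^2}\ge\frac34,
\qquad
\norm{\pi(e_j)\zeta-\zeta}\le\theta+\frac{2\theta}{\kappa}\le\frac{3\theta}{\kappa}.
\]
The spectral theorem for the abelian group $V$ gives a unique finite measure $\mu$ on $\Sol$ such that
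\[
\langle\pi(v)\zeta,\zeta\rangle=\int\exp\big(2\pi i\,x(v)/p\big)\,d\mu(x)\qquad\text{for all }v\in V.
\]
Its total mass is $\norm{\zeta}^2$. Since $G$ fixes $\zeta$, the left side is unchanged when $v$ is replaced by $gv$. Uniqueness then shows that $\mu$ is $G$-invariant.

For $a\not\equiv0\pmod p$, we have $|e^{2\pi ia/p}-1|\ge2\sin(\pi/p)\ge4/p$. Hence
\[
\frac{16}{p^2}\,\mu\{x(1,j)\ne0\}
\le\int\big|e^{2\pi i\,x(1,j)/p}-1\big|^2\,d\mu(x)
=\norm{\pi(e_j)\zeta-\zeta}^2
\le\frac{9\theta^2}{\kappa^2}.
\]
Robustness gives $\mu\{x\ne0\}\le\rho dp^2\theta^2/\kappa^2=1/4$. So $\mu\{0\}\ge1/2$.

The number $\mu\{0\}$ is the squared norm of the projection of $\zeta$ onto the $V$-invariant vectors. This projection commutes with $\pi(G)$ because $V$ is normal. The projected vector is therefore nonzero and fixed by both $V$ and $G$.
\end{proof}

\begin{corollary}\label{cor:finite}
If $G$ is a finitely presented Kazhdan group and $\calA$ is robust, then $\pi_1X(L)$ is Kazhdan for some finite $L$.
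\end{corollary}

\begin{proof}
By \eqref{eq:pi1} and Lemma~\ref{lem:kazhdan}, $\pi_1X(\infty)$ is Kazhdan. The finite set of words supplied by Fact~\ref{fact:shalom} lies in the normal closure of the relators of $X(L)$ for some finite $L$. For this $L$, the group $\pi_1X(L)$ is a quotient of a Kazhdan group.
\end{proof}

\section{Constructing a Robust System with Few Equations}\label{sec:system}

This section proves the following statement.

\begin{theorem}\label{thm:system}
Let $G$ be a finitely generated Kazhdan group, let $p$ be a prime, and let $\eps\in(0,1)$. For arbitrarily large $d$, there is a robust system over $G$ with $d$ variables and $m\le\eps d/2$ equations.
\end{theorem}

\subsection{The Graph and the Local Code}

Let $H_2$ denote the binary entropy function. Fix $\delta\in(0,1/2)$ with $H_2(\delta)+\delta<\eps/8$.

\begin{lemma}[Uniform mixing]\label{lem:mixing}
For arbitrarily large $d$, there are $s_1,\dots,s_d\in G$, not necessarily distinct, such that in every unitary representation the operator $M=\frac1d\sum_j\pi(s_j)$ satisfies $\norm{M-P}\le\delta/2$.
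\end{lemma}

\begin{proof}
Let $T$ be a finite symmetric generating set with Kazhdan constant $\kappa$, and put
\[
M_0=\frac{1}{2|T|}\sum_{t\in T}\big(I+\pi(t)\big).
\]
This operator is positive semidefinite, and $M_0P=PM_0=P$. If $P\xi=0$, then
\[
\langle(I-M_0)\xi,\xi\rangle=\frac{1}{4|T|}\sum_{t\in T}\norm{\pi(t)\xi-\xi}^2\ge\frac{\kappa^2}{4|T|}\norm{\xi}^2.
\]
Thus $\norm{M_0^k-P}\le(1-\kappa^2/(4|T|))^k$, which is at most $\delta/2$ for all large $k$. Expanding $M_0^k$ writes it as an average of $d=(2|T|)^k$ group elements that do not depend on $\pi$.
\end{proof}

\begin{lemma}[Local code]\label{lem:local}
Let $d\ge8/\eps$ and $r=\lceil\eps d/8\rceil$, so that $r\le\eps d/4$. There is a matrix $Q\in\F_p^{r\times d}$ such that every nonzero vector in $\ker Q$ has at least $\delta d$ nonzero entries.
\end{lemma}

\begin{proof}
This is the Gilbert--Varshamov argument. The number of vectors with fewer than $\delta d$ nonzero entries is at most $2^{H_2(\delta)d}p^{\delta d}<p^r$. A uniformly random matrix sends each nonzero one to zero with probability $p^{-r}$. Apply a union bound.
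\end{proof}

Fix $s_1,\dots,s_d$ and $Q$ from these lemmas. For $x\in\F_p^{G\times[d]}$ and $h\in G$, define two vectors in $\F_p^d$:
\[
x_{\mathrm L}(h)=\big(x(h,j)\big)_{j\in[d]},
\qquad
x_{\mathrm R}(h)=\big(x(hs_j^{-1},j)\big)_{j\in[d]}.
\]
One can picture $x(h,j)$ on an edge from a left vertex $h$ to a right vertex $hs_j$. Our system is
\begin{equation}\label{eq:tanner}
Qx_{\mathrm L}(h)=0\quad\text{and}\quad Qx_{\mathrm R}(h)=0\qquad\text{for all }h\in G.
\end{equation}
It has $d$ variables and $m=2r\le\eps d/2$ equations.

\subsection{Bounding the Density of an Invariant Solution}

\begin{lemma}\label{lem:robust}
The system \eqref{eq:tanner} is $(8/\delta)$-robust.
\end{lemma}

\begin{proof}
By scaling, assume that $\mu$ is an invariant probability measure on $\Sol$. We use the representation on $L^2(\mu)$ given by $(\pi(\gamma)f)(x)=f(\gamma^{-1}x)$. Here $P$ is conditional expectation onto the $G$-invariant sets. Define
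\[
A=\{x:x_{\mathrm L}(1)\ne0\},\qquad A'=\{x:x_{\mathrm R}(1)\ne0\}.
\]

Let $x\in A$. By Lemma~\ref{lem:local}, $x(1,j)\ne0$ for at least $\delta d$ indices $j$. For each such $j$, the $j$th entry of $x_{\mathrm R}(s_j)$ is nonzero, which means that $s_j^{-1}x\in A'$. Similarly, if $x\in A'$, then $x(s_j^{-1},j)\ne0$ for at least $\delta d$ indices, and $s_jx\in A$ for each of them. Consequently,
\begin{equation}\label{eq:neighbors}
M\one_{A'}\ge\delta\ \text{ on }A,\qquad M^*\one_A\ge\delta\ \text{ on }A'.
\end{equation}

Consider the event that both sets have low density:
\[
D=\{P\one_A\le\delta/4\}\cap\{P\one_{A'}\le\delta/4\}.
\]
Up to a null set, $D$ is $G$-invariant. Multiplication by $\one_D$ therefore commutes with $M$, $M^*$, and $P$. Put $u=\one_{D\cap A}$ and $u'=\one_{D\cap A'}$. Then \eqref{eq:neighbors} gives
\[
\delta\norm{u}^2\le\langle u,Mu'\rangle,\qquad
\delta\norm{u'}^2\le\langle u',M^*u\rangle=\langle u,Mu'\rangle.
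\]
Also $0\le Pu\le\delta/4$, so $\norm{Pu}^2=\langle u,Pu\rangle\le\frac\delta4\norm{u}^2$. The same bound holds for $u'$. With Lemma~\ref{lem:mixing}, we obtain
\begin{align*}
\delta\big(\norm{u}^2+\norm{u'}^2\big)
&\le2\langle u,Mu'\rangle\\
&\le2\norm{Pu}\norm{Pu'}+\delta\norm{u}\norm{u'}\\
&\le\Big(\frac\delta4+\frac\delta2\Big)\big(\norm{u}^2+\norm{u'}^2\big).
\end{align*}
It follows that $u=0$, that is, $\mu(D\cap A)=0$. Since $D$ and $\mu$ are invariant and $G$ is countable, almost every $x\in D$ satisfies $x_{\mathrm L}(h)=0$ for all $h$. In other words, $x=0$ almost everywhere on $D$.

Markov's inequality now gives
\[
\mu\{x\ne0\}\le\mu(\Sol\setminus D)\le\frac4\delta\big(\mu(A)+\mu(A')\big).
\]
By invariance, $\mu\{x(s_j^{-1},j)\ne0\}=\mu\{x(1,j)\ne0\}$. So each of $\mu(A)$ and $\mu(A')$ is at most $\sum_j\mu\{x(1,j)\ne0\}$, and the lemma follows.
\end{proof}

This proves Theorem~\ref{thm:system}.

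\section{Homology Growth Along a Chain}\label{sec:growth}

Let $G$ be the kernel of $\SL_3(\Z)\to\SL_3(\Z/p)$. It has finite index in $\SL_3(\Z)$, so it is Kazhdan and has a finite presentation $\langle T\mid R\rangle$. Its congruence quotients modulo $p^k$ are finite $p$-groups, and their kernels have trivial intersection. Chief factors of a finite $p$-group have order $p$. We can therefore refine the congruence series to normal subgroups
\[
G=N_0>N_1>\cdots,\qquad[G:N_i]=p^i,\qquad\bigcap_iN_i=1.
\]

Take a system from Theorem~\ref{thm:system} with $d\ge4|T|/\eps$, and let $V$ be its module. Any group $\Gamma$ generated by $|T|+d$ elements satisfies
\begin{equation}\label{eq:rank}
(1-\eps)\rk(\Gamma)\le(1-\eps)\Big(1+\frac\eps4\Big)d\le\Big(1-\frac{3\eps}{4}\Big)d.
\end{equation}
On the other hand, \eqref{eq:count} gives
\begin{equation}\label{eq:dim}
\dim V_{N_i}=\dim\Sol^{N_i}\ge\Big(1-\frac\eps2\Big)d\,p^i.
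\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}

For the finitely presented case, choose $L$ by Corollary~\ref{cor:finite} and let $\Gamma=\pi_1X(L)$. Let $\Gamma_i$ be the preimage of $N_i$. Then $\Gamma_i$ is normal of index $p^i$, and it is the fundamental group of $X(L)_{N_i}$. Lemma~\ref{lem:exact} gives $d_p(\Gamma_i)\ge\dim\Sol^{N_i}$. The required bound follows from \eqref{eq:rank} and \eqref{eq:dim}.

For the residually $p$ case, let $\overline V$ be the image of $V$ in $\prod_iV_{N_i}$, and let $\Gamma=\overline V\rtimes G$. This is a quotient of $V\rtimes G$, so it is Kazhdan and is generated by $|T|+d$ elements. It embeds in the product of the finite $p$-groups
\[
\Pi_i=V_{N_i}\rtimes(G/N_i).
\]
The subgroup $\Gamma_i=\overline V\rtimes N_i$ is normal of index $p^i$ and maps onto $V_{N_i}$. Again \eqref{eq:rank} and \eqref{eq:dim} give the bound. \qed

\subsection{Proof of Corollary~\ref{cor:growth}}

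Fix $\eps=1/2$. Then $\dim V_{N_i}\ge p^i$ by \eqref{eq:dim}. By Fact~\ref{fact:cornulier}, some torsion-free hyperbolic Kazhdan group $\Lambda$ maps onto $V\rtimes G$. Let $\Lambda_i$ be the preimage of $N_i$. It maps onto $V_{N_i}$, so $d_p(\Lambda_i)\ge p^i$. Its abelianization is finite by Fact~\ref{fact:basic}. This proves the first item.

Given a large $n$, choose $i$ with $p^{i+1}\le n<p^{i+2}$. The group $\Lambda_i$ has at least $p^{p^i-1}$ subgroups of index $p$, one for each hyperplane of $V_{N_i}$. These have index at most $n$ in $\Lambda$. Since $p^i>n/p^2$, the second item follows.

Finally, $\Lambda$ maps onto $\Pi_i$, which has an abelian subgroup of index $p^i$. Every irreducible representation of $\Pi_i$ therefore has dimension at most $p^i\le n$. The squares of these dimensions sum to $|\Pi_i|$. So there are at least $|\Pi_i|/p^{2i}\ge p^{p^i-i}$ such representations, which proves the third item. \qed

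\subsection{Bounding the Condition Number of the Laplacian}

We now prove Theorem~\ref{thm:complex}. Subdivide the finite complex $X(L)$ from the proof of Theorem~\ref{thm:main} into a simplicial complex $X$, and put $\Gamma=\pi_1X$. Let $X_i$ be the cover corresponding to $\Gamma_i$. Its degrees are those of $X$, and $n_i$ is a constant multiple of $p^i$. This gives the second item and the upper bound on the eigenvalues.

For the lower bound, we show that $\calL_1\succeq c_0I$ on \emph{every} finite connected cover of $X$, for one constant $c_0>0$. This is a known consequence of property (T), see~\cite{BN20}, and we include the short argument.

For a unitary representation $\pi$, the cochain complex of $X$ with coefficients in $\pi$ has coboundary operators $\mathsf d_0,\mathsf d_1$ given by fixed finite matrices over $\Z[\Gamma]$. Its first cohomology is $H^1(\Gamma,\pi)$, which is zero. The cochains of a finite cover are obtained by taking $\pi$ to be the corresponding permutation representation.

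If no $c_0$ exists, then there are representations $\pi_k$ and unit 1-cochains $\alpha_k$ with $\norm{\mathsf d_1\alpha_k}\to0$ and $\norm{\mathsf d_0^*\alpha_k}\to0$. In a Hilbert space ultraproduct of the $\pi_k$, these define a unit cochain $\alpha$ with $\mathsf d_1\alpha=0$ and $\mathsf d_0^*\alpha=0$. As the first cohomology vanishes, $\alpha=\mathsf d_0\beta$ for some $\beta$. Then $\norm{\alpha}^2=\langle\mathsf d_0^*\alpha,\beta\rangle=0$, a contradiction.

The third item follows by the covering argument of Lackenby~\cite{Lac09}. Let $z$ be a cocycle on $X_i$ that is not a coboundary, and suppose it is nonzero on $s$ edges. It defines a connected $p$-fold cover $Z$ of $X_i$, whose vertices are pairs $(v,a)$ with $a\in\F_p$. Exactly $2s$ edges of $Z$ leave the set of $n_i$ vertices with $a=0$. Every nonzero eigenvalue of the graph Laplacian $\partial_1\partial_1^\top$ of $Z$ is an eigenvalue of $\calL_1$, and so is at least $c_0$. Testing the graph Laplacian on the indicator of this set gives
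\[
2s\ge c_0\,n_i\Big(1-\frac1p\Big).
\]
Hence $s\ge c_0n_i/4$. \qed

\section{Rank Growth for All Finite-Index Subgroups}\label{sec:absolute}

This section proves Theorem~\ref{thm:absolute}. We add equations that remove every nonzero solution with a finite $G$-orbit. Any finite set of these equations will cost only a small fraction of the dimension.

\subsection{Modifying the System}

Take $p=2$ and $G=\SL_3(\F_3[t])$. This group is finitely generated, Kazhdan, and residually finite. Its matrices of the form $I+fE_{12}$, with $f\in\F_3[t]$, form an infinite elementary abelian $3$-group $U$. Let $T$ be a finite generating set. Take a system from Theorem~\ref{thm:system} with $d\ge4|T|/\eps$, and let $V$ be its module.

List the finite-index normal subgroups of $G$ as $G_1,G_2,\dots$. Each intersection $G_k\cap U$ is infinite. We can therefore choose finite subgroups $K_k\le G_k\cap U$ with
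\[
\sum_{k\ge1}\frac1{|K_k|}\le\frac\eps4.
\]
Put $\sigma_k=\sum_{g\in K_k}g\in\F_2[G]$. Let $V^{(J)}$ be the quotient of $V$ by the submodule generated by the elements $\sigma_ke_j$ with $k\le J$ and $j\in[d]$. Let $W$ be the quotient of $V$ by the submodule generated by all the $\sigma_ke_j$. Our group is
\[
\Gamma=W\rtimes G.
\]
It is Kazhdan because it is a quotient of $V\rtimes G$, and it satisfies \eqref{eq:rank}. It has infinitely many finite-index subgroups because $G$ does.

\subsection{The Finite-Index Subgroups}

\begin{lemma}\label{lem:subgroups}
Every finite-index subgroup of $\Gamma$ has the form $W\rtimes N$, with $N$ of finite index in $G$.
\end{lemma}

\begin{proof}
The element $\sigma_k$ acts on $W_{G_k}$ as multiplication by the odd number $|K_k|$. So every $e_j$ vanishes in $W_{G_k}$. These elements generate $W_{G_k}$ as a $G$-module, and hence $W_{G_k}=0$.

Let $H\le\Gamma$ have finite index, and let $H_0$ be its normal core. Then $W/(W\cap H_0)$ is a finite $G$-module, so some $G_k$ acts trivially on it. It is thus a quotient of $W_{G_k}=0$. We conclude that $W\le H$, and $H=W\rtimes(H\cap G)$.
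\end{proof}

\begin{lemma}\label{lem:generators}
If $N\le G$ has finite index, then $\rk(W\rtimes N)\ge(1-3\eps/4)\,d\,[G:N]$.
\end{lemma}

\begin{proof}
Suppose that $(w_1,n_1),\dots,(w_b,n_b)$ generate $W\rtimes N$. Let $W'$ be the $\F_2[N]$-submodule generated by $w_1,\dots,w_b$. All the generators lie in the subgroup $W'\rtimes N$, so $W'=W$.

Lift $w_1,\dots,w_b$ to $V$. As an $\F_2[N]$-module, $V$ is generated by the finitely many elements $ge_j$, where $g$ runs over representatives of $N\backslash G$. In $W$, each of these is an $\F_2[N]$-linear combination of $w_1,\dots,w_b$. These finitely many identities already hold in $V^{(J)}$ for some finite $J$. Thus $V^{(J)}$ is generated by $b$ elements over $\F_2[N]$.

By residual finiteness, there is a finite-index normal subgroup $N'$ of $G$ with $N'\le N$ and $N'\cap K_k=1$ for all $k\le J$. The previous paragraph gives
\[
\dim V^{(J)}_{N'}\le b\,[N:N'].
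\]

For a lower bound, note that $V^{(J)}_{N'}$ is the quotient of $V_{N'}$ by the span of the elements $g\sigma_ke_j$. For fixed $k$ and $j$, such an element depends only on the double coset $N'gK_k$. There are $[G:N']/|K_k|$ of these double cosets. Using \eqref{eq:count}, we get
\[
\dim V^{(J)}_{N'}\ge\Big(d-m-\sum_{k\le J}\frac{d}{|K_k|}\Big)[G:N']\ge\Big(1-\frac{3\eps}{4}\Big)d\,[G:N'].
\]
Comparing the two bounds proves the lemma.
\end{proof}

Since $[\Gamma:W\rtimes N]=[G:N]$, Theorem~\ref{thm:absolute} follows from Lemmas~\ref{lem:subgroups} and~\ref{lem:generators} and inequality \eqref{eq:rank}. \qed

\begin{thebibliography}{DKPZ22}

\bibitem[AJN11]{AJN11}
M.~Ab\'ert, A.~Jaikin-Zapirain, and N.~Nikolov.
The rank gradient from a combinatorial viewpoint.
\emph{Groups Geom. Dyn.} 5, 2011.

\bibitem[AN12]{AN12}
M.~Ab\'ert and N.~Nikolov.
Rank gradient, cost of groups and the rank versus Heegaard genus problem.
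\emph{J. Eur. Math. Soc.} 14, 2012.

\bibitem[ALW01]{ALW01}
N.~Alon, A.~Lubotzky, and A.~Wigderson.
Semi-direct product in groups and zig-zag product in graphs: connections and applications.
\emph{FOCS}, 2001.

\bibitem[BN20]{BN20}
U.~Bader and P.~W. Nowak.
Group algebra criteria for vanishing of cohomology.
\emph{J. Funct. Anal.} 279, 2020.

\bibitem[BHV08]{BHV08}
B.~Bekka, P.~de la Harpe, and A.~Valette.
\emph{Kazhdan's Property (T)}.
Cambridge University Press, 2008.

\bibitem[CMV04]{CMV04}
P.-A. Cherix, F.~Martin, and A.~Valette.
Spaces with measured walls, the Haagerup property and property (T).
\emph{Ergodic Theory Dynam. Systems} 24, 2004.

\bibitem[Cor05]{Cor05}
Y.~de Cornulier.
A note on quotients of word hyperbolic groups with Property (T).
Preprint, 2005.

\bibitem[CT11]{CT11}
Y.~de Cornulier and R.~Tessera.
A characterization of relative Kazhdan property T for semidirect products with abelian groups.
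\emph{Ergodic Theory Dynam. Systems} 31, 2011.

\bibitem[DKPZ22]{DKPZ22}
M.~Ding, R.~Kyng, M.~Probst Gutenberg, and P.~Zhang.
Hardness results for Laplacians of simplicial complexes via sparse-linear equation complete gadgets.
arXiv:2202.05011, 2022.

\bibitem[Ers11]{Ers11}
M.~Ershov.
Kazhdan quotients of Golod--Shafarevich groups. With appendices by A.~Jaikin-Zapirain.
\emph{Proc. London Math. Soc.} 102, 2011.

\bibitem[FMW23]{FMW23}
M.~Fr\k{a}czyk, S.~Mellick, and A.~Wilkens.
Poisson--Voronoi tessellations and fixed price in higher rank.
Preprint, 2023.

\bibitem[HP20]{HP20}
T.~Hutchcroft and G.~Pete.
Kazhdan groups have cost 1.
\emph{Invent. Math.} 221, 2020.

\bibitem[Lac05]{Lac05}
M.~Lackenby.
Expanders, rank and graphs of groups.
\emph{Israel J. Math.} 146, 2005.

\bibitem[Lac09]{Lac09}
M.~Lackenby.
Large groups, property $(\tau)$ and the homology growth of subgroups.
\emph{Math. Proc. Cambridge Philos. Soc.} 146, 2009.

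\bibitem[MW04]{MW04}
R.~Meshulam and A.~Wigderson.
Expanders in group algebras.
\emph{Combinatorica} 24, 2004.

\bibitem[Osi11]{Osi11}
D.~Osin.
Rank gradient of torsion groups.
\emph{Bull. London Math. Soc.} 43, 2011.

\bibitem[Sch12]{Sch12}
J.-C. Schlage-Puchta.
A $p$-group with positive rank gradient.
\emph{J. Group Theory} 15, 2012.

\bibitem[Sha00]{Sha00}
Y.~Shalom.
Rigidity of commensurators and irreducible lattices.
\emph{Invent. Math.} 141, 2000.

\bibitem[SS96]{SS96}
M.~Sipser and D.~A. Spielman.
Expander codes.
\emph{IEEE Trans. Inform. Theory} 42, 1996.

\bibitem[Tan81]{Tan81}
R.~M. Tanner.
A recursive approach to low complexity codes.
\emph{IEEE Trans. Inform. Theory} 27, 1981.

\end{thebibliography}

\end{document}
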